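\documentclass[conference,a4paper]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{cite}
\usepackage{amsthm,amsfonts}
\usepackage[cmex10]{amsmath}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{From Two-Sided Soft-Minoration to Communication Sublinear in the Approximate Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Let $M$ be a matrix of rank $r$ with entries in $[-1,1]$.
We show that two parties holding a row index and a column index can estimate the corresponding entry to within $\epsilon$ by exchanging $O((r/\epsilon)^{2/3})$ bits.
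Hence a Boolean function of approximate rank $r$ has randomized communication complexity $O(r^{2/3})$.
To our knowledge the best previous bound was $O(r)$, and it was open whether that bound is tight.
Our tool is a soft form of Sudakov's minoration in which both distributions are arbitrary: an entropic transport cost bounds the information needed to make the product of two conditional covariances small.
We also find the exact threshold for sublinear communication: inner products can be estimated with $o(r)$ bits in all $r$-dimensional normed spaces if and only if $\epsilon\sqrt{r}\to\infty$.
For Boolean functions we do not determine the optimal exponent, which lies between $1/4$ and $2/3$.
\end{abstract}

\section{Introduction}
Given a matrix $M\colon\mathcal{X}\times\mathcal{Y}\to[-1,1]$, suppose that Alice holds $x\in\mathcal{X}$ and Bob holds $y\in\mathcal{Y}$.
Let ${\sf R}_\epsilon(M)$ be the least worst-case length of a public-coin protocol after which, on every input, Bob knows $M(x,y)$ to within $\epsilon$ with probability at least $2/3$.
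If $M$ has rank $r$, then $M(x,y)=\ip{x}{y}$ for vectors $x$ and $y$ in the unit balls of an $r$-dimensional normed space and of its dual.
Alice can send the nearest point of a net, so ${\sf R}_\epsilon(M)=O(r\ln(2/\epsilon))$, and for constant $\epsilon$ one-way protocols can do no better in general \cite{knr}.
We prove that for every $\epsilon\in(0,1]$,
\begin{align}
{\sf R}_\epsilon(M)\le C(r/\epsilon)^{2/3},
\label{e_main}
\end{align}
where $C$ denotes a universal constant that may change from line to line.

The main motivation for \eqref{e_main} is the rank method in communication complexity.
The approximate rank of $F\colon\mathcal{X}\times\mathcal{Y}\to\{0,1\}$ is the least rank $r$ of a matrix within $1/3$ of $F$ in every entry.
Private-coin protocols for $F$ need $\Omega(\ln r)$ bits \cite{krause}, and the log-approximate-rank conjecture \cite{ls} asserted that a power of $\ln r$ suffices.
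Chattopadhyay, Mande and Sherif \cite{cms} refuted it with a function that needs $\Omega(r^{1/4})$ bits, and \cite{cgs} raised the exponent to $1/3$ in the analogous problem for parity decision trees.
In the other direction, G\'al and Syed \cite{gs} gave deterministic protocols of length $O(r)$, which is optimal in that model, and quantum protocols of length $O(\sqrt{r}\ln r)$.
For randomized protocols these works leave open the whole range from $r^{1/4}$ to $r$, and we know of no earlier sublinear bound.
For the exact rank, square-root bounds were proved by Lovett \cite{lovett} and sharpened by Sudakov and Tomon \cite{st}.
They rely on the rank-halving step of Nisan and Wigderson \cite{nw}, which needs an exactly constant submatrix and does not apply to an approximating matrix.
Inner products have also been studied in special normed spaces, such as symmetric ones \cite{abf}.

Our approach is related to minoration.
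Sudakov's inequality \cite{sudakov} says that a set which correlates weakly with a Gaussian vector has a short description.
Liu \cite{liu} proved a soft version for non-Gaussian $Y$.
With $\rho(y):=\ln\E[e^{\ip{X}{y}}]$, he passes through the entropic transport cost in
\begin{align}
\E[\rho(Y)]\ge\sup_{P_{XY}\in\Pi(P_X,P_Y)}\{\E[\ip{X}{Y}]-I(X;Y)\},
\label{e_liu}
\end{align}
where $\Pi$ denotes the set of couplings, and bounds that cost from below by the information needed to describe $X$ approximately.
In our setting $X$ and $Y$ are the two inputs.
Since $|M|\le1$, no coupling of them has a large correlation.

Theorem~\ref{thm_soft} implies a bound of a similar form that treats $X$ and $Y$ symmetrically.
For centered, finitely supported $P_X$ and $P_Y$ we show that
\begin{align}
\E[\rho(Y)]\ge\inf\{I(X;W)+I(Y;W)\},
\label{e_soft}
\end{align}
where the infimum is over Markov chains $X-W-Y$ with the given marginals such that $\Cov(X|W)^{1/2}\Cov(Y|W)^{1/2}$ has operator norm at most $2$.
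The proof uses a perturbation of an optimal coupling in place of the type classes and convex geometry of \cite{liu}.
The players cannot sample $W$ jointly, but a concave potential shows that they make progress when each samples a separate copy.
After $O(k)$ bits, the part of $M(x,y)$ that neither of them can compute alone is an inner product of two Euclidean vectors of squared length $O(r/k)$.
Estimating it takes $O(r^2/(k\epsilon)^2)$ more bits, and the choice $k=(r/\epsilon)^{2/3}$ gives \eqref{e_main}.

Several ingredients have precedents.
Trading information for small conditional covariance is the subject of the pinning lemmas for a single random vector \cite{rt}\cite{eldan}.
For $k$ nats they reduce the operator norm above to order $k^{-1/2}$, whereas we need $k^{-1}$.
A correlated reweighting of rows and columns underlies the square-root bounds in \cite{rothvoss}\cite{bks}.
The perturbation technique is familiar from network information theory \cite{ga}.
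Finally, the scheme of sending coarse descriptions and then sketching the residuals appears, with the same exponent $2/3$, in the protocol of \cite{gmrsw} for estimating the collision probability of two distributions.

\section{Preliminaries}
Information is measured in nats and message lengths in bits.
The sets $\mathcal{X}$ and $\mathcal{Y}$ are finite unless stated otherwise.
For distributions $\alpha$ on $\mathcal{X}$ and $\beta$ on $\mathcal{Y}$, write $M(\alpha,y)$, $M(x,\beta)$ and $M(\alpha,\beta)$ for the averages of $M$, and put
\begin{align}
M_{\alpha\beta}(x,y):={}&M(x,y)-M(\alpha,y)\nonumber\\
&-M(x,\beta)+M(\alpha,\beta).
\label{e_center}
\end{align}
Let $\sigma_1(\alpha,\beta)\ge\sigma_2(\alpha,\beta)\ge\dots$ be the singular values of the matrix $N$ with entries $\sqrt{\alpha(x)}M_{\alpha\beta}(x,y)\sqrt{\beta(y)}$.

\begin{lem}\label{lem_spec}
Let $M$ be any real matrix and $\sigma_i=\sigma_i(\alpha,\beta)$.
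\begin{enumerate}
\item[(a)] $\sigma_1$ is the maximum of $\E[f(X)M(X,Y)g(Y)]$ under $\alpha\times\beta$, over $f,g$ of mean zero and variance at most one.
\item[(b)] The number $m$ of nonzero $\sigma_i$ is at most $\rank M$, and $\sum_i\sigma_i^2\le\max|M|^2$.
\item[(c)] There are $\mathbb{R}^m$-valued maps $\phi,\psi$ of mean zero such that $M_{\alpha\beta}(x,y)=\ip{\phi(x)}{\psi(y)}$ on the supports of $\alpha$ and $\beta$, and
$\Cov_\alpha(\phi)=\Cov_\beta(\psi)=\diag(\sigma_1,\dots,\sigma_m)$.
\item[(d)] If $M(x,y)=\ip{\phi(x)}{\psi(y)}+a(x)+b(y)$ on these supports, for any $\phi,\psi,a,b$, then the nonzero $\sigma_i$ are the nonzero singular values of $\Cov_\alpha(\phi)^{1/2}\Cov_\beta(\psi)^{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Multiply the matrix $[\sqrt{\alpha(x)}M(x,y)\sqrt{\beta(y)}]$ on the left and right by the orthogonal projections that annihilate $\sqrt{\alpha}$ and $\sqrt{\beta}$.
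The result is $N$, which gives (a) and (b).
The singular value decomposition of $N$ gives (c).
In (d) the terms $a,b$ cancel in \eqref{e_center}, so $N=ST^{\top}$ with $S^{\top}S=\Cov_\alpha(\phi)$ and $T^{\top}T=\Cov_\beta(\psi)$.
Now take polar decompositions of $S$ and $T$.
\end{proof}

For positive semidefinite $A$ and $B$, Horn's inequality \cite[Theorem~3.3.14]{hj} states that $\sum_i s_i(AB)^{1/2}\le\sum_i (s_i(A)s_i(B))^{1/2}$, where $s_i$ denotes the singular values in decreasing order.
Consequently
\begin{align}
\sum_i s_i(AB)^{1/2}\le\tfrac12(\tr A+\tr B).
\label{e_horn}
\end{align}

Information is converted into bits by the following result of Li and El~Gamal.
\begin{lem}\cite{leg}\label{lem_sim}
Let $(X,U)$ take finitely many values, and let $I_2:=I(X;U)/\ln2$.
Using public randomness independent of $X$, a party who knows $X$ can send a prefix-free message of expected length at most $I_2+\log_2(I_2+1)+5$ from which the other party decodes a variable with conditional law $P_{U|X}$.
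\end{lem}

The last step of our protocols is the standard hyperplane sketch (cf.\ \cite{knr}).
\begin{lem}\label{lem_sketch}
Suppose that Alice and Bob hold Euclidean vectors $u$ and $v$ with $|u|^2,|v|^2\le\Lambda$.
With public coins, a message of $\lceil2\Lambda^2/(\delta\epsilon^2)\rceil$ bits from Alice lets Bob estimate $\ip{u}{v}$ to within $\epsilon$ with probability at least $1-\delta$.
\end{lem}
\begin{proof}
Append one coordinate, equal to $0$ in $v$, so that $|u|^2=\Lambda$.
For a public standard Gaussian vector $G$, Alice sends $\xi=\sgn\ip{G}{u}$.
Then $\sqrt{\pi\Lambda/2}\,\xi\ip{G}{v}$ has mean $\ip{u}{v}$ and variance at most $\pi\Lambda^2/2$.
Average independent repetitions and apply Chebyshev's inequality.
\end{proof}

\section{General $P_X$ and $P_Y$}\label{sec_general}
We first prove the minoration, and then turn it into one round of communication.
Nothing in this section depends on the rank.

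\begin{thm}\label{thm_soft}
Let $M$ be a real matrix, $P_X$ and $P_Y$ any distributions, and $\lambda>0$.
There is a Markov chain $X-W-Y$ with marginals $P_X$ and $P_Y$, in which $W$ takes finitely many values, such that
\begin{align}
\sigma_1(P_{X|W=w},P_{Y|W=w})\le\lambda\quad\text{for every }w,
\label{e_op}
\end{align}
and
\begin{align}
\E[M(X,Y)]-M(P_X,P_Y)\ge\lambda\big(I(X;W)+I(Y;W)\big).
\label{e_info}
\end{align}
\end{thm}
\begin{proof}
On the compact set of pairs $\alpha\ll P_X$, $\beta\ll P_Y$, define the continuous function
\begin{align}
J(\alpha,\beta):=M(\alpha,\beta)-\lambda D(\alpha\|P_X)-\lambda D(\beta\|P_Y).
\end{align}
Maximize $\sum_wp_wJ(\alpha_w,\beta_w)$ over finite mixtures with $p_w>0$, $\sum_wp_w\alpha_w=P_X$ and $\sum_wp_w\beta_w=P_Y$.
The maximum is attained, because the convex hull of the graph of $J$ is compact.
Under the law $p_w\alpha_w(x)\beta_w(y)$ the objective equals
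\begin{align}
\E[M(X,Y)]-\lambda I(X;W)-\lambda I(Y;W).
\end{align}
The mixture with one component has value $M(P_X,P_Y)$, so a maximizer satisfies \eqref{e_info}.

Fix a component $(\alpha,\beta)$ of the maximizer, and take $f,g$ as in Lemma~\ref{lem_spec}(a).
For small $\eta>0$, split this component into the two equally weighted pairs
\begin{align}
\alpha_\pm:=(1\pm\eta f)\alpha,\qquad\beta_\pm:=(1\pm\eta g)\beta,
\end{align}
with the same sign on both sides.
The constraints are preserved, and
\begin{align}
\tfrac12\sum_\pm M(\alpha_\pm,\beta_\pm)-M(\alpha,\beta)&=\eta^2\E[fMg],\\
\tfrac12\sum_\pm D(\alpha_\pm\|P_X)-D(\alpha\|P_X)&=\tfrac12\sum_\pm D(\alpha_\pm\|\alpha)\nonumber\\
&=\tfrac{\eta^2}{2}\E[f^2]+O(\eta^4),
\end{align}
with a similar identity for $\beta$.
The split cannot increase the objective.
Letting $\eta\to0$ gives $\E[fMg]\le\frac{\lambda}{2}(\E[f^2]+\E[g^2])\le\lambda$, which is \eqref{e_op}.
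\end{proof}

\begin{rem}
Take $M(x,y)=\ip{x}{y}$, centered marginals, and $\lambda=2$.
Since $I(X;Y)\le I(X;W)$, the coupling in Theorem~\ref{thm_soft} satisfies
$\E[\ip{X}{Y}]-I(X;Y)\ge I(X;W)+I(Y;W)$.
Together with \eqref{e_liu} and Lemma~\ref{lem_spec}(d), this proves \eqref{e_soft}.
\end{rem}

The actual inputs of the players have a joint law unrelated to this coupling, and each player's message may also change the conditional law of the other input.
The following quantities measure progress in spite of this.

\begin{defn}
For a distribution $Q$ on $\mathcal{X}\times\mathcal{Y}$, let $\sigma_i=\sigma_i(Q_X,Q_Y)$, and define
\begin{align}
\nu(Q):=\sum_i\sigma_i,\qquad
\Phi(Q):=\sum_i\sqrt{\sigma_i}.
\end{align}
For $t>0$, let $\Phi_t(Q):=\sum_{i\colon\sigma_i\ge t}\sqrt{\sigma_i}$.
\end{defn}

\begin{cor}\label{cor_round}
Suppose that $|M|\le1$, $(X,Y)\sim Q$, and $\tau>0$.
There are channels $P_{U|X}$ and $P_{V|Y}$ with finite output sets such that, when they are applied independently,
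\begin{align}
I(X;U)+I(Y;V)&\le16/\tau,
\label{e_cost}\\
\E[\Phi(Q_{XY|UV})]&\le\Phi(Q)-\Phi_\tau(Q)/16.
\label{e_gain}
\end{align}
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm_soft} to $Q_X$ and $Q_Y$ with $\lambda=\tau/8$, and set $P_{U|X}:=P_{W|X}$ and $P_{V|Y}:=P_{W|Y}$.
Then $(X,U)$ and $(Y,V)$ have the laws of $(X,W)$ and $(Y,W)$ in that theorem.
The left side of \eqref{e_info} is at most $2$, so \eqref{e_cost} holds.

Let $\phi,\psi$ be given by Lemma~\ref{lem_spec}(c) for $(Q_X,Q_Y)$.
In the chain $X-W-Y$, put $A:=\Cov(\phi(X)|W)$ and $B:=\Cov(\psi(Y)|W)$.
By the law of total covariance, Lemma~\ref{lem_spec}(d) and \eqref{e_op},
\begin{align}
\E[A],\,\E[B]\preceq\diag(\sigma_i),\qquad\|A^{1/2}B^{1/2}\|\le\lambda.
\label{e_AB}
\end{align}
Let $P$ be the spectral projection of $A$ for the interval $[0,\lambda]$, and let $P^{\perp}$ be the complementary projection.
Then $\|PA^{1/2}\|\le\sqrt{\lambda}$.
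Also $\|P^{\perp}B^{1/2}\|\le\sqrt{\lambda}$, because for every unit vector $z$,
\begin{align}
\sqrt{\lambda}\,|P^{\perp}B^{1/2}z|\le|P^{\perp}A^{1/2}B^{1/2}z|\le\lambda.
\end{align}

Fix $i\le m$.
Write $e$ for the $i$th basis vector, $s:=\sqrt{\sigma_i}$, $u:=A^{1/2}e-se$ and $v:=B^{1/2}e-se$.
We have
\begin{align}
se=(PA^{1/2}e+P^{\perp}B^{1/2}e)-(Pu+P^{\perp}v).
\end{align}
Each bracket is a sum of two orthogonal vectors, and the first has length at most $\sqrt{2\lambda}=\sqrt{\tau}/2$.
Therefore
\begin{align}
|u|^2+|v|^2\ge s^2/4\quad\text{whenever }\sigma_i\ge\tau.
\label{e_far}
\end{align}
On the other hand, expanding the square and using \eqref{e_AB},
\begin{align}
\E[|u|^2]\le2s\big(s-\E[\ip{e}{A^{1/2}e}]\big),
\end{align}
and likewise for $v$ and $B$.
Add these two inequalities and use \eqref{e_far} to obtain
\begin{align}
\E[\ip{e}{(A^{1/2}+B^{1/2})e}]\le2s-\tfrac{s}{8}1\{\sigma_i\ge\tau\}.
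\end{align}
Summing over $i$ yields
\begin{align}
\tfrac12\E[\tr A^{1/2}+\tr B^{1/2}]\le\Phi(Q)-\Phi_\tau(Q)/16.
\label{e_trace}
\end{align}

The left side of \eqref{e_trace} depends only on the separate laws of $A$ and $B$, so we can return to the actual inputs.
Let $A':=\Cov(\phi(X)|U,V)$ and $B':=\Cov(\psi(Y)|U,V)$.
By Lemma~\ref{lem_spec}(d) and \eqref{e_horn},
\begin{align}
\Phi(Q_{XY|UV})\le\tfrac12\big(\tr(A')^{1/2}+\tr(B')^{1/2}\big).
\end{align}
Now $\E[A'|U]\preceq\Cov(\phi(X)|U)$, and the latter matrix has the same law as $A$.
The map $A\mapsto\tr A^{1/2}$ is concave and increasing on positive semidefinite matrices, so $\E[\tr(A')^{1/2}]\le\E[\tr A^{1/2}]$.
The same holds for $B'$ and $B$, and \eqref{e_gain} follows from \eqref{e_trace}.
\end{proof}

\section{The Gaussian Case}\label{sec_gaussian}
If each input is compared with a Gaussian vector instead of with the other input, then classical minoration suffices.
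This loses a logarithmic factor, but the resulting protocol has only two messages.
Section~\ref{sec_rank} does not depend on this section.

For a symmetric convex body $K\subseteq\mathbb{R}^r$ with polar $K^{\circ}$, let $w(K):=\E[\max_{x\in K}\ip{x}{G}]$, where $G$ is standard Gaussian.
The first statement below is Sudakov's inequality, and the second is due to Figiel, Tomczak-Jaegermann and Pisier.
\begin{lem}\cite{pisier}\label{lem_ell}
For $k\ge1$, the body $K$ contains a set of at most $e^k$ points which is a Euclidean net of radius $Cw(K)/\sqrt{k}$.
Moreover, some invertible linear image $K'$ of $K$ satisfies $w(K')w(K'^{\circ})\le Cr\ln(2r)$.
\end{lem}

\begin{thm}\label{thm_two}
If $|M|\le1$, $\rank M=r\ge1$ and $\epsilon\in(0,1]$, then $M(x,y)$ can be estimated to within $\epsilon$, with probability at least $2/3$, by a public-coin protocol with two messages of total length $O((r\ln(2r)/\epsilon)^{2/3})$.
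\end{thm}
\begin{proof}
Write $M(x,y)=\ip{x}{y}$ with $x,y\in\mathbb{R}^r$, and let $K$ be the symmetric convex hull of the vectors $x$, so that $y\in K^{\circ}$.
By Lemma~\ref{lem_ell}, after a linear change of coordinates and its dual we may assume that $w(K)^2=w(K^{\circ})^2\le Cr\ln(2r)$.
Then $K$ and $K^{\circ}$ contain nets of size at most $e^k$ and squared radius $\Lambda=Cr\ln(2r)/k$.
For the nearest net points $\hat{x}$ and $\hat{y}$,
\begin{align}
\ip{x}{y}=\ip{\hat{x}}{y}+\ip{x-\hat{x}}{\hat{y}}+\ip{x-\hat{x}}{y-\hat{y}}.
\end{align}
Bob sends $\hat{y}$.
Alice replies with $\hat{x}$, the second term (which lies in $[-2,2]$) to accuracy $\epsilon/2$, and the message of Lemma~\ref{lem_sketch} for the third term with accuracy $\epsilon/2$ and $\delta=1/3$.
The length is $O(k+\ln(2/\epsilon)+\Lambda^2/\epsilon^2)$.
Take $k=(r\ln(2r)/\epsilon)^{2/3}+1$.
\end{proof}

\section{Matrices of Low Rank}\label{sec_rank}
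We now iterate Corollary~\ref{cor_round} to prove \eqref{e_main}.
Throughout this section $|M|\le1$ and $\rank M\le r$, where $r\ge1$.

Fix a law $P_{XY}$ of the inputs, known to both players.
The \emph{state} of a protocol is the conditional law $Q$ of $(X,Y)$ given all the variables $U,V$ decoded so far.
Both players can compute it.

\begin{lem}\label{lem_reduce}
For every $k>0$ there is a public-coin protocol of expected length at most $Ck$ which stops almost surely, in a state with $\nu(Q)\le r/k$.
\end{lem}
\begin{proof}
While $\nu(Q)>r/k$, the players do the following.
They choose $\tau$ attaining
\begin{align}
\kappa:=\max_{t>0}t\,\Phi_t(Q).
\end{align}
This $\tau$ is one of the $\sigma_i$, so $\tau\le1$ by Lemma~\ref{lem_spec}(b).
They then exchange the variables $U,V$ of Corollary~\ref{cor_round}, using Lemma~\ref{lem_sim} twice with fresh independent randomness.
By \eqref{e_cost} and $\tau\le1$, the expected length of the round given the state is at most $C/\tau$.
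It remains to bound the expected sum of $1/\tau$ over all rounds.

Abbreviate $\nu=\nu(Q)$ and $\Phi=\Phi(Q)$.
For $t>0$, the bound $\Phi_s(Q)\le\kappa/s$ gives
\begin{align}
\sum_{i\colon\sigma_i\ge t}\sigma_i
=\sqrt{t}\,\Phi_t(Q)+\int_t^\infty\frac{\Phi_s(Q)}{2\sqrt{s}}\,ds
\le\frac{2\kappa}{\sqrt{t}}.
\end{align}
At most $r$ of the $\sigma_i$ are nonzero, so for $t=\nu/(2r)$ the left side is at least $\nu/2$.
Hence $\kappa\ge\nu^{3/2}/(6\sqrt{r})$.
Put $u_0:=r/\sqrt{k}$.
We have $\nu\ge\Phi^2/r$ by the Cauchy--Schwarz inequality, and $\nu>u_0^2/r$ because the protocol has not stopped.
Thus
\begin{align}
\kappa\ge\frac{\max\{\Phi,u_0\}^3}{6r^2}.
\label{e_kappa}
\end{align}

Define
\begin{align}
L(u):=\int_0^u\frac{r^2\,ds}{\max\{s,u_0\}^3},\qquad u\ge0.
\end{align}
This function is increasing and concave, and $0\le L\le\frac{3r^2}{2u_0^2}=\frac{3k}{2}$.
Inequality \eqref{e_kappa} says that $\kappa L'(\Phi)\ge1/6$.
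Let $Q'$ be the next state.
By concavity, \eqref{e_gain} and $\Phi_\tau(Q)=\kappa/\tau$,
\begin{align}
\E[L(\Phi(Q'))\,|\,Q]
\le L(\Phi)-\frac{\kappa L'(\Phi)}{16\tau}
\le L(\Phi)-\frac{1}{96\tau}.
\end{align}
Sum this over the first $n$ rounds and let $n\to\infty$.
The expected sum of $1/\tau$ is then at most $96\cdot3k/2=144k$.
Every round contributes at least $1$ to this sum, so the protocol stops almost surely.
\end{proof}

\begin{thm}\label{thm_main}
For every $\epsilon\in(0,1]$ we have ${\sf R}_\epsilon(M)\le C(r/\epsilon)^{2/3}$.
The same bound holds with private coins, and for infinite $\mathcal{X}$ and $\mathcal{Y}$.
\end{thm}
\begin{proof}
Let $k:=(r/\epsilon)^{2/3}$ and $\delta:=1/20$, and first fix $P_{XY}$.
Run the protocol of Lemma~\ref{lem_reduce}, aborting it if it exceeds $Ck/\delta$ bits.
By Markov's inequality this happens with probability at most $\delta$.
Let $\alpha,\beta$ be the marginals of the final state, and take $\phi,\psi$ from Lemma~\ref{lem_spec}(c).
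Almost surely,
\begin{align}
M(X,Y)={}&M(X,\beta)+M(\alpha,Y)-M(\alpha,\beta)\nonumber\\
&+\ip{\phi(X)}{\psi(Y)}.
\label{e_split}
\end{align}
Bob knows the second and third terms.
Alice sends the first to accuracy $\epsilon/4$, using $O(\ln(2/\epsilon))=O(k)$ bits.

Given the final state, $\E[|\phi(X)|^2]=\E[|\psi(Y)|^2]=\nu\le r/k$.
So both squared lengths are at most $\Lambda:=r/(k\delta)$, except with probability $2\delta$.
The players apply Lemma~\ref{lem_sketch} with accuracy $\epsilon/4$ and error probability $\delta$, Alice sending arbitrary bits if her vector is too long.
This takes
\begin{align}
O\Big(1+\frac{r^2}{k^2\epsilon^2}\Big)=O(k)
\end{align}
bits.
Bob adds up the terms of \eqref{e_split}, truncates to $[-1,1]$, and rounds to a multiple of $\epsilon/4$.
His error exceeds $\epsilon$ with probability at most $4\delta=1/5$.

Fixing the coins, we obtain for every $P_{XY}$ a deterministic protocol of length at most $Ck$, with outputs in a fixed finite set, that fails with probability at most $1/5$.
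By Yao's minimax principle \cite{kn}, some public-coin protocol of the same length fails with probability at most $1/5$ on every input.

For the last assertion, note that the rows of $M$ lie in the unit ball of a space of dimension at most $r$ under the supremum norm.
A maximal $\epsilon/4$-separated set of rows therefore has at most $(1+8/\epsilon)^r$ elements, and the same is true for columns.
Each player replaces the input by a nearest element of the corresponding set, which changes $M(x,y)$ by at most $\epsilon/2$.
They run the protocol above on the resulting finite matrix with accuracy $\epsilon/2$.
Newman's theorem \cite{kn} makes the coins private, with error probability at most $1/3$, at an additional cost of $O(\ln(2r)+\ln\ln(9/\epsilon))=O(k)$ bits.
\end{proof}

\begin{cor}\label{cor_bool}
A Boolean function of approximate rank $r\ge1$ has a bounded-error private-coin protocol of length $O(r^{2/3})$.
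\end{cor}
\begin{proof}
Let $M$ have rank $r$ and $|M-F|\le1/3$.
The entries of $\frac34M$ lie in $[-1,1]$.
They are at most $1/4$ where $F=0$, and at least $1/2$ where $F=1$.
Apply Theorem~\ref{thm_main} to $\frac34M$ with $\epsilon=1/10$.
\end{proof}

The absence of logarithms in Theorem~\ref{thm_main} also identifies the accuracy at which linear communication becomes necessary.

\begin{cor}\label{cor_threshold}
Let ${\sf R}(r,\epsilon)$ be the supremum, over all norms on $\mathbb{R}^r$, of the public-coin cost of estimating $\ip{x}{y}$ to within $\epsilon$ when $\|x\|\le1$ and $\|y\|_*\le1$.
For any sequence $\epsilon_r\in(0,1]$,
\begin{align}
{\sf R}(r,\epsilon_r)=o(r)\quad\text{if and only if}\quad\epsilon_r\sqrt{r}\to\infty.
\end{align}
\end{cor}
\begin{proof}
Theorem~\ref{thm_main} gives ${\sf R}(r,\epsilon)\le Cr(\epsilon\sqrt{r})^{-2/3}$, which proves sufficiency.
Conversely, suppose that $\epsilon_r\sqrt{r}\le b$ along a subsequence, where $b\ge1$, and let $n:=\lfloor r/b^2\rfloor$.
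Chakrabarti and Regev \cite{cr} proved that $\Omega(n)$ bits are needed to distinguish $\ip{x}{y}\ge2\sqrt{n}$ from $\ip{x}{y}\le-2\sqrt{n}$ for $x,y\in\{-1,1\}^n$.
The vectors $x/\sqrt{n}$ and $y/\sqrt{n}$ lie in the Euclidean unit ball of $\mathbb{R}^r$, and an estimate of their inner product to within $\epsilon_r\le1/\sqrt{n}$ distinguishes the two cases.
\end{proof}

\begin{rem}
Corollary~\ref{cor_bool} shows that the linear bound of \cite{gs}, although optimal for deterministic protocols, is not optimal for randomized ones.
The bound \eqref{e_main} is tight at $\epsilon=r^{-1/2}$, but we do not claim that it is tight for constant $\epsilon$.
In particular, we do not know whether $O(\sqrt{r})$ bits always suffice, as they do for the exact rank \cite{st}.
\end{rem}

\end{document}
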